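\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd,enumerate}

\newcommand\BP{{\mathbb P}}
\newcommand\BQ{{\mathbb Q}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fS{{\mathfrak S}}
\newcommand\sD{{\mathsf D}}
\newcommand\depth{\operatorname{depth}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\hh{\operatorname{H}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\pd{\operatorname{pd}}
\newcommand\rank{\operatorname{rank}}
\newcommand\size{\operatorname{size}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\RG{{\mathbf R}\Gamma_{\fn}}
\newcommand\lot{\otimes^{\mathbf L}}
\newcommand\lra{\longrightarrow}
\newcommand\ov{\overline}
\newcommand\wt{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{Theorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
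\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem*{Notes}{Notes}

\begin{document}

\title{Buchsbaum rings of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a regular local ring and $I$ an ideal of height $c\ge2$ that is
generated by $c$ elements locally on the punctured spectrum. It is proved that
if $Q/I$ is Buchsbaum, has positive depth, and has dimension at least
$7(c+1)4^c$, then $I$ is generated by $c$ elements. There is no restriction on
the characteristic. Thus, Hartshorne's conjecture on complete intersections
holds for arithmetically Buchsbaum varieties of arbitrary degree, once the
dimension exceeds a bound that depends only on the codimension. With a larger
bound, the same conclusion follows from the existence of a Buchsbaum vector
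bundle of given rank.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth variety of codimension $c$ is defined by $c$ equations near each of
its points, but may need many more globally. Hartshorne \cite{Ha} conjectured
that this cannot happen in projective space when the dimension exceeds $2c$.
Even the asymptotic form of the conjecture, in which $2c$ is replaced by an
unspecified function of $c$, is open. Bounds are known that involve, in
addition, the degree of the variety or of its equations, see \cite{BEL,ESS},
or the number of equations, see \cite{Fa}.

Another approach is to impose conditions on the local cohomology of the
homogeneous coordinate ring. When that ring is Cohen--Macaulay, structure
theorems give the answer in codimension two, see \cite{Ha}, for Gorenstein
rings of codimension three \cite{BE}, and in the linkage class of a complete
intersection \cite{HU}. The next class to consider is that of
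\emph{Buchsbaum} rings, all of whose lower local cohomology modules may be
non-zero. Chang \cite{Ch} settled that case in codimension two; see also
Mohan Kumar and Rao \cite{KR}. The methods of these papers are specific to
codimension two, and we know of no corresponding result for $c\ge3$.

We prove the asymptotic conjecture for Buchsbaum varieties of every
codimension: \emph{Over any field, a smooth arithmetically Buchsbaum variety of
codimension $c\ge2$ and dimension at least $7(c+1)4^c$ is a complete
intersection.} No grading is needed, nor a ground field, and the hypothesis
may be placed on a module other than the ring. The result just stated comes
from the case $M=R$ of the following one.

\begin{Theorem}
Let $Q$ be a regular local ring and $I$ an ideal of height $c\ge2$, such that
$I_\fp$ is generated by $c$ elements for each non-maximal prime $\fp$, and
$R=Q/I$ has positive depth. Let $M$ be a finite $R$-module that is locally
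free of rank $r\ge1$ on the punctured spectrum of $R$.

If $M$ is Buchsbaum and $\dim R\ge7(c+1)r^24^c$, then $I$ is generated by $c$
elements.
\end{Theorem}

Theorem \ref{thm:ci} is more general: it allows the local cohomology of $M$ to
be arbitrary in a range of degrees at each end, whose length grows linearly
with $\dim R$. As an application, isolated log canonical singularities are
complete intersections when their dimension is large compared to their
embedding codimension. Our bound is exponential in $c$, so we do not reach
the linear range predicted by Hartshorne.

The proof has five steps, one to a section. In Section \ref{sec:idempotents}
we construct summands of tensor powers that distinguish small graded vector
spaces from large ones. In Section \ref{sec:powers} they are used to bound
the rank of a morphism of complexes at the closed point. The bound requires
small projective dimension, which a Buchsbaum module need not have.

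That difficulty is overcome in Section \ref{sec:summands}, the central part of
the argument, where the residue field is shown not to split off certain
mapping cones. In Section \ref{sec:buchsbaum} we deduce that a Buchsbaum
module of large dimension, with small Betti numbers on the punctured spectrum,
is Cohen--Macaulay up to modules of finite length. Complete intersections
enter only in Section \ref{sec:ci}. The origins of the techniques are
discussed in the notes that accompany the theorems.

\section{Idempotents}
\label{sec:idempotents}

The \emph{size} of a graded vector space $T$ of finite rank is the number
\[
\size T=\max\{\rank T_{\mathrm{even}}\,,\,\rank T_{\mathrm{odd}}\}\,.
\]
It is not changed by shifting or dualizing. The symmetric group $\fS_w$ acts
on the $w$th tensor power of a graded module, or of a complex, by permuting
factors according to the Koszul sign rule.

In this section $p$ is a prime number or $0$, and $\BZ_{(0)}=\BQ$.

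\begin{theorem}
\label{thm:idempotent}
For each integer $m\ge1$ there exist a positive integer $w\le6m^2$ and an
idempotent $e\in\BZ_{(p)}[\fS_w]$ with the following properties.

If a field $K$ is a $\BZ_{(p)}$-algebra and $T$ is a graded $K$-vector space
of finite rank, then
\begin{enumerate}[\quad\rm(1)]
\item $\size T<m$ implies $eT^{\otimes w}=0$;
\item $\size T\ge3m$ implies $eT^{\otimes w}\ne0$.
\end{enumerate}
\end{theorem}

\begin{Notes}
In characteristic zero, vanishing of a Schur functor is the finiteness
condition studied by Deligne \cite{De}. The use of $p$-integral Young
symmetrizers for such a purpose is due to J.~H.~Smith, in stable homotopy
theory; see \cite[Appendix C]{Ra}. His diagrams are staircases built from
blocks of shape $1\times(p-1)$. We use blocks that are nearly square, in order
to bound $w$ independently of $p$.
\end{Notes}

We need two facts from representation theory.

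\begin{chunk}\textbf{Young symmetrizers.}
\label{ch:young}
Let $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ be a partition of $w$, and
$y\in\BZ[\fS_w]$ a Young symmetrizer of shape $\lambda$. One has $y^2=hy$,
where $h$ is the product of the hook lengths of $\lambda$; see
\cite[4.12 and 4.26]{FH}.

If $T$ is a graded $\BQ$-vector space with $\rank T_{\mathrm{even}}=a$ and
$\rank T_{\mathrm{odd}}=b$, then $yT^{\otimes w}\ne0$ holds if and only if
$\lambda_{a+1}\le b$; see \cite[3.20]{BR} or \cite[1.9]{De}.
\end{chunk}

\begin{lemma}
\label{lem:partition}
For each $m\ge1$ there is a partition $\lambda$ with $\lambda_m\ge m$, whose
diagram has at most $3m$ rows, at most $3m$ columns, at most $6m^2$ boxes, and
no hook length divisible by $p$.
\end{lemma}

\begin{proof}
The hook lengths of the $m\times m$ square lie between $1$ and $2m-1$, so it
has the required properties when $p=0$ or $p\ge2m$.

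Assume $2\le p<2m$, and set
\[
s=\lfloor p/2\rfloor\,,\quad t=p-s\,,\quad u=\lceil m/s\rceil\,,\quad
v=\lceil m/t\rceil\,.
\]
One then has $1\le s\le m-1$ and $s\le t\le s+1$. Divide the quadrant into
blocks with $s$ rows and $t$ columns, indexed by pairs $(i,j)$ of positive
integers. Let $\lambda$ be the union of the blocks with $i+j\le u+v$. The
box $(m,m)$ lies in the block $(u,v)$, so $\lambda_m\ge m$.

Consider a box in the block $(i,j)$ that has, within that block, $f$ boxes to
its right and $g$ boxes below it. Its hook length in $\lambda$ equals
\[
(f+g+1)+(u+v-i-j)p\,.
\]
This is not divisible by $p$, because $1\le f+g+1\le s+t-1=p-1$.

The choices of $u$ and $v$ give $s(u-1)\le m-1$ and $t(v-1)\le m-1$, whence
\[
sv\le tv\le m-1+t\le2m
\quad\text{and}\quad
tu\le su+u\le m+s+\frac{m-1}s\le2m\,.
\]
The last inequality is a rearrangement of $(s-1)(m-1-s)\ge0$. Thus, $\lambda$
has $s(u+v-1)\le3m$ rows and $t(u+v-1)\le3m$ columns, and the number of its
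boxes is
\[
\tfrac12\cdot s(u+v-1)\cdot t(u+v)\le\tfrac12\cdot3m\cdot4m=6m^2\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:idempotent}}]
Take $\lambda$ from Lemma \ref{lem:partition}, and $w$, $y$, $h$ from
\ref{ch:young}. As $h$ is a unit in $\BZ_{(p)}$, the element $e=y/h$ is an
idempotent of $\BZ_{(p)}[\fS_w]$.

Write $T$ as $K\otimes L$, with $L$ a graded free $\BZ_{(p)}$-module. The
module $eL^{\otimes w}$ is a direct summand of $L^{\otimes w}$, so it is free
and its formation commutes with base change. The rank of $eT^{\otimes w}$ may
therefore be computed with $\BQ$ in place of $K$.

Let $a$ and $b$ be the ranks of $T_{\mathrm{even}}$ and $T_{\mathrm{odd}}$.
If both are less than $m$, then $\lambda_{a+1}\ge\lambda_m\ge m>b$. If
$a\ge3m$, then $\lambda_{a+1}=0\le b$. If $b\ge3m$, then
$\lambda_{a+1}\le\lambda_1\le b$. In each case \ref{ch:young} gives the
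desired conclusion.
\end{proof}

\section{Tensor powers of morphisms}
\label{sec:powers}

From now on $(Q,\fn,k)$ denotes a regular local ring of dimension $N$.

Complexes are graded homologically, $\Sigma$ is the shift, and morphisms are
taken in the derived category $\sD(Q)$. As $Q$ is regular, a complex $G$ with
$\hh(G)$ finite is \emph{perfect}: it is isomorphic in $\sD(Q)$ to a bounded
complex of finite free modules, which can be chosen \emph{minimal}, that is,
with $\partial(G)\subseteq\fn G$. For each prime ideal $\fp$ we set
\[
G(\fp)=\hh(k(\fp)\lot_QG)\,,\quad\text{where}\quad k(\fp)=Q_\fp/\fp Q_\fp\,.
\]
The ranks of the modules in a minimal complex are those of the components of
$G(\fn)$. The lowest and the highest degree in which they are non-zero are
denoted $\inf G$ and $\pd G$, respectively; the former is also the lowest
degree in which $\hh(G)$ is non-zero.

We say that $G$ is \emph{$m$-small} if $\size G(\fp)<m$ holds for every prime
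$\fp\ne\fn$. No condition is imposed at $\fn$.

\begin{theorem}
\label{thm:rank}
Let $\gamma\colon G\to G'$ be a morphism of perfect complexes, with
$\inf G\ge0$ and $\pd G'\le\ell$ for some integer $\ell\ge0$.

If $G$ is $m$-small and $N>6m^2\ell$, then the image of the induced map
$\gamma(\fn)\colon G(\fn)\to G'(\fn)$ has size less than $3m$.
\end{theorem}

\begin{Notes}
The proof compares the projective dimension of a tensor power with $\dim Q$.
Such a comparison detects freeness in Auslander's paper \cite{Au}, and
flatness in that of Avramov and Iyengar \cite[\S4]{AI}. Exterior powers of
complexes have been played against the rank of a module by Lebelt \cite{Le},
and by Mohan Kumar, Peterson, and Rao \cite{KPR}. Lemma \ref{lem:vanishing}
is an elementary relative of the results of Avramov, Iyengar, and Neeman
\cite{AIN} on morphisms that factor through torsion complexes.

For our application it is essential that neither $\pd G$ nor $\inf G'$ appears
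in the hypotheses.
\end{Notes}

\begin{lemma}
\label{lem:vanishing}
Let $E$ and $E'$ be perfect complexes with $\inf E\ge0$ and $\pd E'<N$.

If $\hh(E)$ has finite length, then every morphism $E\to E'$ is zero.
\end{lemma}

\begin{proof}
The complex $E$ is obtained by finitely many extensions from complexes
$\Sigma^ik$ with $i\ge0$, and $E'$ from complexes $\Sigma^jQ$ with $j<N$. For
such $i$ and $j$ one has
\[
\Hom_{\sD(Q)}(\Sigma^ik,\Sigma^jQ)=\Ext^{j-i}_Q(k,Q)=0\,,
\]
because $j-i<N=\depth Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:rank}}]
Let $p$ be the characteristic of $k$, so that $Q$ and all the fields $k(\fp)$
are $\BZ_{(p)}$-algebras. Choose $w$ and $e$ as in Theorem
\ref{thm:idempotent}. We may assume that $G$ and $G'$ are minimal complexes
and that $\gamma$ is a chain map. Set
\[
E=eG^{\otimes w}\quad\text{and}\quad E'=e(G')^{\otimes w}\,,
\]
and let $\varepsilon\colon E\to E'$ be the restriction of $\gamma^{\otimes w}$.
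Being direct summands of the tensor powers, $E$ and $E'$ are bounded complexes
of finite free modules, with $\inf E\ge0$ and $\pd E'\le w\ell<N$.

The K\"unneth isomorphism is natural and $\fS_w$-equivariant, so for every
$\fp$ it identifies $\varepsilon(\fp)$ with the map
\[
eG(\fp)^{\otimes w}\lra eG'(\fp)^{\otimes w}
\]
induced by $\gamma(\fp)$. For $\fp\ne\fn$, Theorem \ref{thm:idempotent}(1)
gives $E(\fp)=0$, and hence $\hh(E)_\fp=0$. Thus, $\hh(E)$ has finite length,
and Lemma \ref{lem:vanishing} yields $\varepsilon(\fn)=0$.

Let $T$ be the image of $\gamma(\fn)$. The maps $G(\fn)\to T\to G'(\fn)$ are
a split surjection and a split injection, so the image of $\varepsilon(\fn)$
is isomorphic to $eT^{\otimes w}$. We get $eT^{\otimes w}=0$, and then
Theorem \ref{thm:idempotent}(2) gives $\size T<3m$.
\end{proof}

\section{Summands of mapping cones}
\label{sec:summands}

Theorem \ref{thm:rank} gives no direct information on the cone of $\gamma$.
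Here we show that, after a change of rings, it puts a restriction on that cone
as well.

\begin{theorem}
\label{thm:summand}
Let $G\xrightarrow{\gamma}G'\to C\to\Sigma G$ be an exact triangle of perfect
complexes, with $\inf G\ge0$ and $\pd G'\le\ell$ for some integer $\ell\ge0$,
and with $\hh(C)$ of finite length.

If $G$ is $m$-small and $N\ge12m^2(\ell+1)$, then $\Sigma^ik$ is not a direct
summand of $C$ for any $i$ with $\ell+2-N\le i\le-1$.
\end{theorem}

\begin{Notes}
In the application $C$ is built from the lower local cohomology of a module,
so this step is void for Cohen--Macaulay modules. In codimension two, Chang
\cite{Ch} controls that cohomology by presenting the variety as a degeneracy
locus of a map between sums of twisted bundles of differential forms. No such
presentation is used here.

The proof moves a copy of $k$ to degree $-1$ by factoring out regular
parameters. Duality ensures that fewer than half of them are used up.
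\end{Notes}

\begin{lemma}
\label{lem:split}
Let $\psi\colon F\to k$ be a morphism, with $F$ perfect and $\inf F\ge0$.

If $\hh_0(\psi)$ is a split surjection of $Q$-modules, then $\psi(\fn)$ has
rank $N$ in degree $1$.
\end{lemma}

\begin{proof}
Form the truncation triangle
$\tau_{\ge1}F\to F\to\hh_0(F)\to\Sigma\tau_{\ge1}F$. Every morphism
$\tau_{\ge1}F\to k$ is zero, so $\psi$ is the composition of $F\to\hh_0(F)$
and $\hh_0(\psi)$. In degree $1$ the map $\psi(\fn)$ thus factors as
\[
\hh_1(k\lot_QF)\lra\Tor^Q_1(k,\hh_0(F))\lra\Tor^Q_1(k,k)\cong k^N\,.
\]
The first map is surjective because $\hh_0(k\lot_Q\tau_{\ge1}F)=0$, and the
second one is surjective because $\hh_0(\psi)$ is split.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:summand}}]
Suppose that $\Sigma^ik$ is a direct summand of $C$, with $i$ in the given
range.

We first arrange that $i>-N/2$. Set $(-)^*=\mathbf{R}\!\Hom_Q(-,Q)$. There
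is an exact triangle
\[
\Sigma^\ell(G')^*\lra\Sigma^\ell G^*\lra\Sigma^{\ell+1}C^*\lra
\Sigma^{\ell+1}(G')^*\,.
\]
It satisfies the hypotheses of the theorem. Indeed, dualizing minimal
complexes gives $\inf\Sigma^\ell(G')^*\ge0$ and $\pd\Sigma^\ell G^*\le\ell$.
The homology of $C^*$ has finite length, and $\Sigma^\ell(G')^*$ is $m$-small
because $G'(\fp)\cong G(\fp)$ for $\fp\ne\fn$. Since $k^*\simeq\Sigma^{-N}k$,
the complex $\Sigma^{\ell+1}C^*$ has a direct summand $\Sigma^{i'}k$ with
\[
i+i'=\ell+1-N\,.
\]
The integer $i'$ lies in the same range as $i$, and the larger of the two
exceeds $-N/2$. Passing to the dual triangle if necessary, we may thus assume
$-N/2<i\le-1$.

Choose a minimal generating set $x_1,\dots,x_N$ of $\fn$, and set
\[
q=-1-i\quad\text{and}\quad\ov Q=Q/(x_1,\dots,x_q)\,.
\]
The local ring $(\ov Q,\ov\fn,k)$ is regular, and its dimension satisfies
\begin{equation}
\label{eq:dimension}
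\tag{3.1.1}
\ov N=N+1+i>N/2\ge6m^2(\ell+1)\,.
\end{equation}
Let $\ov G$, $\ov G{}'$, and $\ov C$ be the complexes obtained by applying
$\ov Q\lot_Q-$. Over $\ov Q$ one has $\inf\ov G\ge0$ and
$\pd\ov G{}'\le\ell$, the complex $\ov G$ is $m$-small, and $\hh(\ov C)$ has
finite length.

The complex $\ov Q\lot_Qk$ is represented by the Koszul complex over $\ov Q$
on the sequence $0,\dots,0,x_{q+1},\dots,x_N$, which begins with $q$ zeros.
It therefore has $\Sigma^qk$ as a direct summand in $\sD(\ov Q)$. As
$i+q=-1$, we obtain a split epimorphism
\[
\pi\colon\ov C\lra\Sigma^{-1}k\,.
\]

Let $\iota\colon D\to\ov C$ be the canonical morphism from
$D=\tau_{\ge-1}\ov C$. Embed the composition $D\to\ov C\to\Sigma\ov G$ in an
exact triangle, and choose $\varphi$ so as to get a morphism of exact
triangles in $\sD(\ov Q)$:
\[
\begin{CD}
\ov G@>>>F@>>>D@>>>\Sigma\ov G\\
@|@VV{\varphi}V@VV{\iota}V@|\\
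\ov G@>>>\ov G{}'@>{\rho}>>\ov C@>>>\Sigma\ov G
\end{CD}
\]
The top row shows that $F$ is perfect with $\inf F\ge-1$, and that it is
$m$-small, as $\hh(D)$ has finite length. It also shows that
$\hh_{-1}(F)\to\hh_{-1}(D)$ is bijective. Since $\hh_{-1}(\iota)$ is
bijective, so is $\hh_{-1}(\rho\varphi)$. Consequently,
$\hh_{-1}(\pi\rho\varphi)$ is a split surjection.

By Lemma \ref{lem:split}, applied over $\ov Q$ to $\Sigma(\pi\rho\varphi)$,
the map $(\pi\rho\varphi)(\ov\fn)$ has rank $\ov N$ in degree $0$. The image
of $\varphi(\ov\fn)$ then has size at least $\ov N$, and $\ov N>3m$ holds by
\eqref{eq:dimension}.

On the other hand, one has $\inf\Sigma F\ge0$ and
$\pd\Sigma\ov G{}'\le\ell+1$. In view of \eqref{eq:dimension}, Theorem
\ref{thm:rank} applies to $\Sigma\varphi$, and shows that the image of
$\varphi(\ov\fn)$ has size less than $3m$. This is a contradiction.
\end{proof}

The range of $i$ in the theorem cannot be extended at either end.

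\begin{example}
The ideal $\fn$ is $2$-small, and the inclusion $\fn\to Q$ has cone $k$; here
$\ell=0$, $i=0$, and $N$ is arbitrary. The dual morphism has cone
$\Sigma^{1-N}k$.
\end{example}

\section{Buchsbaum modules}
\label{sec:buchsbaum}

In this section $M$ is a finite $Q$-module of dimension $d$, and $c=N-d$.

Local cohomology is indexed by superscripts, as usual, and so are the
truncations of the complex $\RG M$ that computes it. For an integer $a\ge1$ we
set
\[
Z_a(M)=\tau^{\ge a+1}\tau^{\le d-a}\RG M\,.
\]
We say that $M$ satisfies condition $(\mathrm B_a)$ if $\hh^j_\fn(M)$ has
finite length for each $j<d$, and $Z_a(M)$ is isomorphic in $\sD(Q)$ to a
direct sum of shifts of $k$. Buchsbaum modules satisfy $(\mathrm B_1)$; see
\ref{ch:schenzel}.

\begin{theorem}
\label{thm:buchsbaum}
Assume that $M$ is $m$-small and satisfies $(\mathrm B_a)$.

If $N\ge12m^2(c+2a-1)$, then there is an exact sequence of $Q$-modules
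\[
0\lra\hh^0_\fn(M)\lra M\lra\wt M\lra\hh^1_\fn(M)\lra0
\]
where $\wt M$ is Cohen--Macaulay of dimension $d$, and $\size\wt M(\fn)<3m$.
\end{theorem}

\begin{Notes}
When $M$ is Cohen--Macaulay, this is just Theorem \ref{thm:rank} for the
identity of $M$. When $c=0$ and $M$ is graded, the condition $Z_2(M)=0$
describes vector bundles without inner cohomology, for which a sharp splitting
criterion is proved in \cite{KPR}.

Some relation between $m$ and $N$ is necessary. For $N\ge3$ the second syzygy
module of $k$ is Buchsbaum and $N$-small, and has depth $2$.
\end{Notes}

\begin{chunk}\textbf{Schenzel's criterion.}
\label{ch:schenzel}
The module $M$ is \emph{Buchsbaum} if the difference between the length of
$M/\boldsymbol xM$ and the multiplicity $e(\boldsymbol x;M)$ is the same for
all systems of parameters $\boldsymbol x$ of $M$. When $M$ is a module over a
quotient ring of $Q$, this may be tested over either ring.

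By \cite[2.3]{Sc}, the module $M$ is Buchsbaum if and only if
$\tau^{\le d-1}\RG M$ is isomorphic in $\sD(Q)$ to a complex of $k$-vector
spaces. Such a complex is isomorphic to its homology, and local cohomology
modules are artinian, so Buchsbaum modules satisfy $(\mathrm B_1)$.
\end{chunk}

\begin{lemma}
\label{lem:hull}
Assume that $\hh^j_\fn(M)$ has finite length for $j<d$. For $1\le s<d$, let
$M^{(s)}$ be the cone of the canonical morphism $\tau^{\le s}\RG M\to M$.
\begin{enumerate}[\quad\rm(1)]
\item The complex $M^{(s)}$ is perfect, and $M_\fp\simeq(M^{(s)})_\fp$ for
$\fp\ne\fn$.
\item One has $\hh_i(M^{(s)})=0$ unless $1-s\le i\le0$. For $i<0$ these
modules have finite length, and there is an exact sequence
\[
0\lra\hh^0_\fn(M)\lra M\lra\hh_0(M^{(s)})\lra\hh^1_\fn(M)\lra0\,.
\]
\item One has $\pd M^{(s)}\le N-s-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertions (1) and (2) are read off the homology exact sequence of the
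triangle defining $M^{(s)}$. Applying $\RG$ to that triangle does not change
its first term, so it yields $\RG M^{(s)}\simeq\tau^{\ge s+1}\RG M$. There
are isomorphisms
\[
\hh_i(k\lot_QM^{(s)})\cong\Ext^{N-i}_Q(k,M^{(s)})
\cong\Ext^{N-i}_Q(k,\RG M^{(s)})\,.
\]
The first one is self-duality of the Koszul resolution of $k$, and the second
one holds because $k$ is $\fn$-torsion. The last module is zero for
$N-i\le s$, which proves (3).
\end{proof}

\begin{lemma}
\label{lem:relations}
Let $\partial\colon Q^\beta\to Q^\alpha$ be given by a matrix with entries in
$\fn$, where $\alpha\ge1$. If the cokernel of $\partial$ has finite length,
then $\beta\ge N$.
\end{lemma}

\begin{proof}
The cokernel maps onto $Q/J$, where $J$ is generated by the $\beta$ entries of
the first row. Thus $J$ is $\fn$-primary, and Krull's height theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:buchsbaum}}]
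The bound on $N$ implies $d\ge2a$ and $N>3m$. The octahedral axiom, applied
to the morphisms $\tau^{\le a}\RG M\to\tau^{\le d-a}\RG M\to M$, gives an
exact triangle
\[
M^{(a)}\xrightarrow{\ \gamma\ }M^{(d-a)}\lra\Sigma Z_a(M)\lra\Sigma M^{(a)}\,.
\]
Set $\ell=c+2a-2$. By Lemma \ref{lem:hull}, the complex $M^{(a)}$ is
$m$-small, and one has
\[
\inf\Sigma^{a-1}M^{(a)}\ge0\quad\text{and}\quad
\pd\Sigma^{a-1}M^{(d-a)}\le(a-1)+(N-d+a-1)=\ell\,.
\]

The cone of $\Sigma^{a-1}\gamma$ is $\Sigma^aZ_a(M)$. By hypothesis, it is a
finite direct sum of complexes $\Sigma^{a-j}k$ with $a+1\le j\le d-a$. For
these values of $j$ one has
\[
\ell+2-N=2a-d\le a-j\le-1\,.
\]
As $N\ge12m^2(\ell+1)$, Theorem \ref{thm:summand} shows that the sum is empty.
Thus, $\gamma$ is an isomorphism, and Theorem \ref{thm:rank}, applied to
$\Sigma^{a-1}\gamma$, gives $\size M^{(a)}(\fn)<3m$.

Let $G$ be a minimal complex representing $M^{(a)}$. We have just shown that
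each $G_i$ has rank less than $3m$, and hence less than $N$.

Set $t=\inf G$. The module $\hh_t(G)$ is the cokernel of $G_{t+1}\to G_t$, so
by Lemma \ref{lem:relations} it does not have finite length. Lemma
\ref{lem:hull}(2) now shows that $t=0$, that $G$ is a minimal free resolution
of $\wt M=\hh_0(G)$, and that the desired exact sequence exists. In
particular, $\dim\wt M=d$.

Set $u=\pd G$, and suppose $u>c$. By local duality $\Ext^u_Q(M,Q)$ has finite
length, and hence so does $\Ext^u_Q(\wt M,Q)$. The latter is the cokernel of
$G_{u-1}^*\to G_u^*$, which contradicts Lemma \ref{lem:relations}. Thus
$\pd\wt M\le c$ holds, and $\wt M$ is Cohen--Macaulay by the
Auslander--Buchsbaum formula.
\end{proof}

The theorem shows that a Buchsbaum ring of large dimension and small
codimension can fail to be Cohen--Macaulay only if it has low depth, or has
points of high multiplicity on its punctured spectrum:

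\begin{corollary}
Let $R=Q/I$ be a Buchsbaum ring with $\depth R\ge2$, where $I$ has height
$c\ge2$. Assume that $R_\fp$ has multiplicity at most $\mu$ for each
non-maximal prime $\fp\supseteq I$.

If $\dim R\ge7(c+1)\mu^24^c$, then $R$ is Cohen--Macaulay.
\end{corollary}

\begin{proof}
Fix such a prime $\fp$. Local duality gives $\Ext^i_Q(R,Q)_\fp=0$ for $i>c$,
so $R_\fp$ is Cohen--Macaulay of codimension $c$ over $Q_\fp$. Make the
residue field infinite by a flat extension, and factor out $\dim R_\fp$
general linear combinations of regular parameters of $Q_\fp$. This preserves
Betti numbers, and produces a module of length at most $\mu$ over a regular
local ring of dimension $c$. Induction on length bounds its $i$th Betti number
by $\mu\binom ci$.

Thus, $R$ is $m$-small for $m=\mu2^{c-1}+1$. Since $m\le\frac34\mu2^c$, one
has $12m^2\le7\mu^24^c$. Theorem \ref{thm:buchsbaum} applies with $a=1$, and
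$R=\wt R$ holds because $\depth R\ge2$.
\end{proof}

\section{Complete intersections}
\label{sec:ci}

In view of \ref{ch:schenzel}, the Main Theorem is contained in the case $a=1$
of the next result.

\begin{theorem}
\label{thm:ci}
Let $I$ be an ideal of $Q$ of height $c\ge2$, such that $I_\fp$ is generated
by $c$ elements for each prime $\fp\ne\fn$, and $R=Q/I$ has positive depth.
Let $M$ be a finite $R$-module that is locally free of rank $r\ge1$ on the
punctured spectrum of $R$.

If $M$ satisfies $(\mathrm B_a)$ and $\dim R\ge7(c+2a-1)r^24^c$, then $I$ is
generated by $c$ elements. If, in addition, $\depth M\ge2$, then $M$ is free
over $R$.
\end{theorem}

\begin{Notes}
Theorem \ref{thm:buchsbaum} reduces the problem to ideals with few generators
compared to the dimension, which is the situation of Faltings' criterion
\cite{Fa}. As we have bounds on the relations as well, Krull's height theorem
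is all that is needed.
\end{Notes}

\begin{lemma}
\label{lem:generators}
Let $R$ be a noetherian local ring, and $L$ the cokernel of a map
$R^\beta\to R^\alpha$ whose matrix has entries in the maximal ideal.

If $\dim R>\alpha\beta$, and $L_\fp$ is generated by $s$ elements for each
non-maximal prime $\fp$, then $\alpha\le s$.
\end{lemma}

\begin{proof}
By the height theorem, some non-maximal prime $\fp$ contains all $\alpha\beta$
entries of the matrix. The vector space $k(\fp)\otimes_RL$ then has rank
$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\emph{\ref{thm:ci}}]
Let $\fp\ne\fn$ be a prime of $Q$. If $\fp\not\supseteq I$, then $M_\fp=0$.
Otherwise $I_\fp$ is generated by a regular sequence of length $c$, and $M_\fp$
is minimally resolved over $Q_\fp$ by $r$ copies of a Koszul complex, so
$\size M(\fp)=r2^{c-1}$. Thus, $M$ is $m$-small for $m=r2^{c-1}+1$. As
$c\ge2$, one has $m\le\frac34r2^c$, and hence
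\[
N\ge\dim M=\dim R\ge12m^2(c+2a-1)>(3m)^2\,.
\]

Let $\wt M$ be the module given by Theorem \ref{thm:buchsbaum}. It has
positive depth and agrees with $M$ away from $\fn$, so its submodule $I\wt M$,
which has finite length, is zero. The Betti numbers of $\wt M$ over $Q$ are
less than $3m$. Tensoring a minimal presentation with $R$ and using Lemma
\ref{lem:generators}, we see that $\wt M$ is generated by $r$ elements.

Choose a surjection $R^r\to\wt M$. At each non-maximal prime of $R$ it is a
surjection of free modules of rank $r$, so its kernel has finite length. Since
$\depth R>0$, we get $\wt M\cong R^r$. When $\depth M\ge2$ one has
$M\cong\wt M$, so $M$ is free.

It follows that the Betti numbers $\beta_i$ of $R$ over $Q$ are less than
$3m$. A minimal presentation of $I$ over $Q$ induces an exact sequence
\[
R^{\beta_2}\lra R^{\beta_1}\lra I/I^2\lra0\,.
\]
Lemma \ref{lem:generators} now yields $\beta_1\le c$, as desired.
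\end{proof}

We record the geometric statements mentioned in the introduction.

\begin{corollary}
\label{cor:projective}
Let $K$ be a field and $X\subset\BP^{n+c}_K$ a closed subscheme that is a
local complete intersection of pure codimension $c\ge2$. Each one of the
following conditions implies that $X$ is a complete intersection.
\begin{enumerate}[\quad\rm(1)]
\item $X$ is arithmetically Buchsbaum and $n\ge7(c+1)4^c$.
\item There exist an integer $a\ge1$ and a vector bundle $\mathcal E$ on $X$
of rank $r\ge1$, with $n\ge7(c+2a-1)r^24^c$, such that
$\hh^i(X,\mathcal E(t))=0$ for $a\le i\le n-a$ and all $t\in\BZ$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $Q$ be the localization of $K[x_0,\dots,x_{n+c}]$ at its homogeneous
maximal ideal, and $I$ the extension to $Q$ of the saturated ideal of $X$.
The ring $R=Q/I$ has dimension $n+1$ and positive depth. Local equations for
$X$ pull back to local equations for the punctured cone, so $I_\fp$ is
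generated by $c$ elements for $\fp\ne\fn$.

In case (1) take $M=R$ and $a=1$. In case (2) let $M$ be the localization of
$\bigoplus_{t\ge0}\hh^0(X,\mathcal E(t))$. It is locally free of rank $r$ on
the punctured spectrum of $R$, so $\hh^j_\fn(M)$ has finite length for
$j\le n$, by local duality. For $i\ge1$ one has
$\hh^{i+1}_\fn(M)\cong\bigoplus_{t\in\BZ}\hh^i(X,\mathcal E(t))$, whence
$Z_a(M)=0$.

In both cases Theorem \ref{thm:ci} shows that $I$ is generated by $c$
elements. By the graded version of Nakayama's Lemma, the ideal of $X$ is
generated by $c$ forms.
\end{proof}

\begin{corollary}
Let $R$ be the local ring of a normal variety over an algebraically closed
field at an isolated singular point, of embedding codimension $c\ge2$. Assume
that $R$ is $F$-injective if the characteristic is positive, and Du Bois (for
instance, log canonical) if it is zero.

If $\dim R\ge7(c+1)4^c$, then $R$ is a complete intersection.
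\end{corollary}

\begin{proof}
Log canonical singularities are Du Bois by \cite{KK}. Singularities that are
$F$-injective or Du Bois, and have isolated non-Cohen--Macaulay locus, are
Buchsbaum by \cite{BMS}. Write $R=Q/I$ with $Q$ regular and $I$ prime of
height $c$. For non-maximal $\fp\supseteq I$ the ring $R_\fp$ is regular, so
$I_\fp$ is generated by $c$ elements. Now apply the Main Theorem with $M=R$.
\end{proof}

The hypotheses on depth and on dimension are both needed.

\begin{example}
If $J\subsetneq\fn$ is generated by a regular sequence of length $c$, with
$2\le c<N$, then $R=Q/\fn J$ agrees with $Q/J$ on the punctured spectrum. Its
only non-zero local cohomology module below degree $\dim R$ is
$\hh^0_\fn(R)=J/\fn J$, so it is Buchsbaum by \ref{ch:schenzel}. It is not a
complete intersection, however large $N$ is.

The union of two linear spaces of dimension $c\ge2$ meeting at the origin of
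$2c$-dimensional affine space has an isolated singularity. Its local ring is
Buchsbaum of depth one and dimension $c$, so it is not a complete intersection
either.
\end{example}

\begin{remark}
Let $Q$, $I$, and $R$ be as in Theorem \ref{thm:ci}, with
$\dim R\ge7(c+2a-1)4^c$, but make no assumption on local cohomology. The
proofs above show that $Z_a(R)$ never has a shift of $k$ as a direct summand,
and that it is zero if and only if $R$ is a complete intersection.

The splitting has to take place in the derived category. Our argument does
not decide whether it suffices that $\fn$ annihilate each module
$\hh^j_\fn(R)$ with $j<\dim R$.
\end{remark}

\end{document}
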